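# The Dolbeault lemma fails in Hilbert space and holds in L¹

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $q\ge1$ we construct a $C^\infty$, $\bar\partial$-closed $(0,q)$-form on $\ell^2$ that is not exact on any open set. It can be chosen with regularity arbitrarily close to real analyticity. It follows that the Newlander–Nirenberg theorem fails for Hilbert manifolds. In the other direction, we solve the $\bar\partial$-equation locally in every degree on every $L^1$ space. Among spaces with a symmetric basis, local solvability characterizes $\ell^1$. Finally, $H^1(\Omega,\mathcal O)\ne0$ for every nonempty open $\Omega\subset\ell^\infty$, so Cartan's Theorem B fails for the structure sheaf of a Banach space.

## 1. Introduction

Is every smooth $\bar\partial$-closed form on a complex Banach space locally exact? The best previous results are the following.

* **Positive results.** Lempert proved local exactness for real analytic forms in any Banach space [L1, Proposition 3.2], and for Lipschitz $(0,1)$-forms on $\ell^1$ [L2]. To my knowledge, local exactness of smooth $(0,q)$-forms with $q\ge2$ was not known in any infinite-dimensional Banach space.
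* **Weaker notions of solution.** Raboin [R] solved the equation on thin subspaces of Hilbert space, and Yu and Zhang [YZ] solved it in Gaussian $L^2$ spaces. Mongodi [Mo] treated the dual problem for metric currents with bounded support, allowing solutions with unbounded support.
* **Counterexamples.** Coeuré found a nowhere exact closed $(0,1)$-form of class $C^1$ on $\ell^2$ (see [Ma]). Lempert [L2] found one of class $C^{p-1}$ on $\ell^p$, for integer $p$. Patyi [P] obtained a $C^\infty$ example on a sum of spaces $\ell_p^{n(p)}$ with $p\to\infty$.
* **Sheaf cohomology.** Lempert [L3] proved that $H^q(\Omega,\mathcal O)=0$ for $q\ge1$ when $\Omega$ is pseudoconvex in a space with an unconditional basis.

The central case, smooth forms on Hilbert space, remained open; see [L2, §1], [P, §1] and [PS, §6]. So did the Newlander–Nirenberg problem for Hilbert manifolds [P, §3]. We settle both.

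### Conventions

Spaces are complex, smoothness is in the Fréchet sense, and "closed" means $\bar\partial$-closed. A $(0,q)$-form takes values in the bounded alternating conjugate-$q$-linear forms.

A *primitive* of a $(0,q)$-form $f$ is a locally bounded $(0,q-1)$-form $U$ whose pullback to each finite-dimensional affine subspace is continuous and satisfies $\bar\partial U=f$ in the sense of distributions. This includes all continuous solutions.

Let $E_n$ be $\mathbb C^n$ with the norm $|z|_2=(\frac1n\sum|z_j|^2)^{1/2}$. Consider the following property of a Banach space $X$.

**(F)** There is $C$ such that for every $n$ there are operators $I_n:\ell_\infty^n\to X$ and $P_n:X\to E_n$ with $\|I_n\|\le1$, $\|P_n\|\le C$ and $P_nI_nz=z$.

This holds if $X$ contains uniformly complemented copies of $\ell_2^n$, or uniform copies of $\ell_\infty^n$ (which are complemented by Hahn–Banach). Examples are $c_0$ and all infinite-dimensional spaces $C(K)$ and $L^p$, $1<p\le\infty$. By [FT, Pi], every infinite-dimensional space of nontrivial type, in particular every uniformly convex one, contains uniformly complemented copies of $\ell_2^n$.

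### Results

**Theorem A.** *Let $X$ satisfy (F), let $q\ge1$, and let $\Sigma\subset X$ be countable. Let $M_k>0$ satisfy $(M_k/k!)^{1/k}\to\infty$. There is a closed $C^\infty$ $(0,q)$-form $f$ on $X$ such that*
$$\sup_{k\ge0}\ \sup_{\|x\|\le S}\frac{\|D^kf(x)\|}{M_k}<\infty\qquad\text{for every }S<\infty,\tag{1}$$
*and $f$ has no primitive near any point of $\Sigma$. In particular, if $X$ is separable, $f$ can be chosen to have no primitive on any nonempty open set.*

Thus local exactness fails in every Gevrey class of order greater than $1$, and even in quasianalytic classes. This is sharp: for $M_k=C^kk!$, forms satisfying (1) are real analytic, and closed ones are locally exact.

Recall that $X$ is an *$\mathcal L_1$-space* if, for some $\beta$, every finite-dimensional subspace lies in one that is $\beta$-isomorphic to some $\ell_1^n$. Every $L^1$ space is an example.

**Theorem B.** *For every $\mathcal L_1$-space $X$ there is $c>0$ with the following property. Let $q\ge1$ and $1\le k\le\infty$. Let $f$ be a closed $C^\infty$ $(0,q)$-form on $B(a,R)$ whose derivatives of each order $\le k+2$ are bounded. Then $f$ has a $C^k$ primitive on $B(a,cR)$ whose derivatives of each order $\le k$ are bounded.*

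So every smooth closed form on such a space has local $C^k$ primitives for every finite $k$. The neighborhood may depend on $k$ unless all derivatives of $f$ are bounded on a common ball.

The next result addresses Lempert's question "why $l^1$ of all Banach spaces?" [L2].

**Theorem C.** *Let $X$ have a symmetric basis that is not equivalent to the standard basis of $\ell^1$. Then $X$ carries a closed $C^\infty$ $(0,1)$-form, with all derivatives bounded on bounded sets, that has no primitive on any nonempty open set.*

**Theorem D.** *For every nonempty open $\Omega\subset\ell^\infty$, including $\ell^\infty$ itself, $H^1(\Omega,\mathcal O)\neq0$.*

Section 2 gives a short proof that the Dolbeault lemma fails for $(0,1)$-forms on $\ell^2$, together with Theorem C. Sections 3, 4 and 5 prove Theorems A, B and D. Section 6 gives consequences for almost complex structures and metric currents.

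Throughout, $d\theta$ is normalized Haar measure on the unit circle $\mathbb T$ or on $\mathbb T^n$. Writing $\partial/\partial\bar\zeta$ in polar coordinates gives, for smooth $h$ and $s>0$,
$$\frac{d}{ds}\Big(s^{-m}\int_{\mathbb T}h(s\theta)\theta^{-m}d\theta\Big)=2s^{-m}\int_{\mathbb T}\frac{\partial h}{\partial\bar\zeta}(s\theta)\,\theta^{-m-1}d\theta.\tag{2}$$

## 2. The obstruction

We use more almost orthogonal vectors than polynomials of degree $m$ can interpolate. A function with very small $\bar\partial$ can nevertheless take arbitrary unimodular values on them. The idea is related to the failure of polynomial approximation on the Hilbert ball [NS].

**Definition.** An *$(m,\eta,K)$-system* in $X$ is a finite family of vectors $v_\alpha\in X$ and functionals $\phi_\alpha\in X^*$, with $\|v_\alpha\|=\|\phi_\alpha\|=\phi_\alpha(v_\alpha)=1$, such that:

* **(S1)** $|\phi_\alpha(v_\beta)|\le\eta$ for $\alpha\ne\beta$.
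* **(S2)** For each $x$, at most $K$ indices satisfy $|\phi_\alpha(x)|>\eta\|x\|$.
* **(S3)** There are $c_\alpha\in\mathbb C$ with $\sum|c_\alpha|=1$ and $\sum c_\alpha P(v_\alpha)=0$ for all holomorphic $m$-homogeneous polynomials $P$.

Condition (S3) is automatic when the number of vectors exceeds the dimension of the space of $m$-homogeneous polynomials on their span.

Given a system, choose $\sigma_\alpha\in\mathbb T$ with $\sigma_\alpha c_\alpha=|c_\alpha|$, and put
$$\mu(h)=\sum_\alpha c_\alpha\int_{\mathbb T}h(\theta v_\alpha)\theta^{-m}d\theta.$$
The measure $\mu$ has total variation at most $1$. By (S3), it annihilates functions holomorphic on $B(0,2)\cap\operatorname{span}\{v_\alpha\}$.

Fix a smooth radial $\chi:\mathbb C\to[0,1]$ with $\chi(t)=0$ for $|t|\le\frac1{16}$ and $\chi(t)=1$ for $|t|\ge\frac18$. Put
$$u(x)=\sum_\alpha\sigma_\alpha\,\phi_\alpha(x)^m\chi(\phi_\alpha(x)).\tag{3}$$

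**Lemma 1.** *If $R\ge1$ and $\eta\le1/(16R)$, then $\mu(u)=1$ and*
$$\sup_{\|x\|\le R}\|D^k\bar\partial u(x)\|\le C_kKm^k8^{-m},$$
*where $C_k$ depends only on $k$.*

*Proof.* By (S1), $u(\theta v_\alpha)=\sigma_\alpha\theta^m$, so $\mu(u)=1$. Next,
$$\bar\partial u=\sum_\alpha\sigma_\alpha\phi_\alpha^m\,\frac{\partial\chi}{\partial\bar t}(\phi_\alpha)\,d\bar\phi_\alpha.$$
A summand vanishes at $x$ with all its derivatives unless $\frac1{16}<|\phi_\alpha(x)|<\frac18$. By (S2) at most $K$ summands remain, and each contributes at most $C_km^k8^{-m}$. ∎

The next lemma passes from failing estimates to a single form. Reductions of this kind appear in [Ma, P].

**Lemma 2.** *Let $\mathcal Z$ be a Fréchet space of closed smooth $(0,q)$-forms on $X$. Suppose that for every ball $B$ and every continuous seminorm $p$ on $\mathcal Z$ there are $f_m\in\mathcal Z$ and continuous linear functionals $T_m$ on $\mathcal Z$ such that:*

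1. *$|T_m(f)|\le\sup_B\|U\|$ whenever $U$ is a primitive of $f\in\mathcal Z$ on $B$;*
2. *$\sup_m p(f_m)<\infty$ and $|T_m(f_m)|\to\infty$.*

*Then for each countable $\Sigma\subset X$, some $f\in\mathcal Z$ has no primitive near any point of $\Sigma$.*

*Proof.* The forms with a primitive on $B$ bounded by $L$ form a convex symmetric set. If its closure had an interior point, that closure would contain $\{p\le1\}$ for some continuous seminorm $p$. Then $|T_m|\le L$ on $\{p\le1\}$, contradicting condition 2. So the set is nowhere dense. Apply Baire's theorem with $B=B(a,1/i)$, $a\in\Sigma$ and $i,L\in\mathbb N$. ∎

### Proof of Theorem C

Renorm $X$ so that $\|e_i\|=1$ and the norm is invariant under permutations and unimodular multiplications of the coordinates. Put $\varphi(s)=\|e_1+\dots+e_s\|$. Averaging over permutations gives, for every finite set $G$,
$$\sum_{i\in G}|x_i|\le\frac{|G|}{\varphi(|G|)}\|x\|.\tag{4}$$
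Hence $\varphi(s)/s$ is nonincreasing. It tends to $0$, because the basis is not equivalent to that of $\ell^1$.

Suppose there is $C$ such that, for each $K$, some $s$ satisfies $\varphi(Ks)\le C\varphi(s)$. Then $K$ disjoint blocks of length $s$ span a $C$-isomorphic copy of $\ell_\infty^K$. In this case we use Theorem A, whose proof is independent of Theorem C.

Otherwise, for every $\eta>0$ there is $K$ with $\varphi(Ks)\ge2\varphi(s)/\eta$ for all $s$. This is the case for $\ell^p$, $1<p<\infty$. We construct an $(m,\eta,K)$-system for every $m$, using the classical Reed–Solomon design.

Let $s$ be a large prime, and identify $s^2$ basis indices with $\mathbb F_s^2$. For each polynomial $\alpha$ over $\mathbb F_s$ of degree at most $2m$, let $G_\alpha$ be its graph, and set
$$v_\alpha=\frac1{\varphi(s)}\sum_{i\in G_\alpha}e_i,\qquad\phi_\alpha(x)=\frac{\varphi(s)}s\sum_{i\in G_\alpha}x_i.$$
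These have norm one by (4). There are $s^{2m+1}>(s^2)^m$ vectors, so (S3) holds. Distinct graphs share at most $2m$ points, so (S1) holds for large $s$. For $\|x\|\le1$ and any $K$ distinct indices, apply (4) to the union of the graphs and count the overlaps separately:
$$\sum_\alpha|\phi_\alpha(x)|\le\frac{\varphi(s)}s\Big(\frac{Ks}{\varphi(Ks)}+mK^2\Big)\le K\eta$$
for large $s$. This proves (S2).

Let $\mathcal Z$ be the Fréchet space of closed $(0,1)$-forms with all derivatives bounded on bounded sets. Fix a ball $B(a,2r)$ and a seminorm $p$, which we may take to be the $C^k$ norm on $B(0,S)$. Put $R=1+(S+\|a\|)/r$ and $\eta=1/(16R)$, and take the systems just constructed.

For $f\in\mathcal Z$, pull $f$ back to $Y=\operatorname{span}\{v_\alpha\}$ by $y\mapsto a+ry$. Choose a smooth primitive $U_f$ on the finite-dimensional space $Y$, and set $T_m(f)=\mu(U_f)$. Since $\mu$ annihilates holomorphic functions, $T_m$ is well defined and satisfies condition 1 of Lemma 2. It is continuous by the open mapping theorem for $\bar\partial$ on $C^\infty(Y)$.

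Put $f_m=2^m\bar\partial[u((x-a)/r)]$. By Lemma 1, $T_m(f_m)=2^m$. Also $p(f_m)\to0$, because $K$ is independent of $m$. Apply Lemma 2 with $\Sigma$ dense. ∎

## 3. All degrees and sharp regularity

For $q\ge2$ we take products. This requires a nearly optimal relation between $\eta$, $m$ and the dimension.

**Lemma 3.** *Let $\lambda$ be an integer so large that $\eta=\eta_\lambda:=8\sqrt{\log(6\lambda)/\lambda}<1$. There is $K=K_\lambda$ with the following property. For all large $m$, with $n=\lambda m$, there is an $(m,\eta,K)$-system in $E_n$ with $N\le2^n$ members and*
$$v_\alpha\in\{\pm1\}^n,\qquad\phi_\alpha(z)=\frac1n\sum_jv_{\alpha j}z_j.$$
*It is also an $(m,\eta,K)$-system in $\ell_\infty^n$.*

*Proof.* Choose $N=(6\lambda)^m=e^{n\eta^2/64}$ independent uniform sign vectors. Condition (S3) holds because
$$\binom{n+m-1}{m}\le(e(\lambda+1))^m<N.$$
For fixed $z$ with $|z|_2\le1$, Hoeffding's inequality for the real and imaginary parts gives
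$$\Pr\big(|\phi_\alpha(z)|>\eta/2\big)\le4e^{-n\eta^2/16}.$$
Thus (S1) fails with probability at most $4N^2e^{-n\eta^2/16}$, which tends to $0$.

The unit ball of $E_n$ has an $\eta/2$-net with at most $(5/\eta)^{2n}$ points. If (S2) fails, some point of the net has $|\phi_\alpha|>\eta/2$ for $K$ indices. This has probability at most
$$(5/\eta)^{2n}\big(4Ne^{-n\eta^2/16}\big)^K=4^K(5/\eta)^{2n}e^{-3Kn\eta^2/64},$$
which tends to $0$ if $K$ is large in terms of $\eta$. The last assertion follows from $|z|_2\le\|z\|_\infty$. ∎

Let $\Delta^n$ denote the closed unit polydisc, and let $\mu$ be the measure attached to such a system.

**Lemma 4.** *There are measures $\tau_1,\dots,\tau_n$ on $\Delta^n$ such that, for all $h$ smooth near $\Delta^n$,*
$$\mu(h)=\sum_j\int\frac{\partial h}{\partial\bar z_j}\,d\tau_j,\qquad\sum_j\|\tau_j\|\le\Lambda:=4n(e\sqrt\lambda)^m.$$

*Proof.* Put $b=\max_j\sup_{\Delta^n}|\partial h/\partial\bar z_j|$. By the Hahn–Banach and Riesz theorems, it suffices to show $|\mu(h)|\le\Lambda b$.

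Set $t=\lambda^{-1/2}$ and $\mu_t(h)=t^{-m}\mu(h(t\,\cdot))$. Integrating (2) along the discs through the $v_\alpha$ gives
$$|\mu(h)-\mu_t(h)|\le2nt^{-m}b.$$

Let $\mathcal C_j$ be the Cauchy integral over $\mathbb T$ in the $j$th variable. The Cauchy–Pompeiu formula gives $|(1-\mathcal C_j)h|\le2b$. At a point of modulus $t$, the Cauchy kernel has $L^2(\mathbb T)$ norm $(1-t^2)^{-1/2}$, which also bounds its $L^1$ norm. Put $H=\mathcal C_1\cdots\mathcal C_nh$. Since
$$h-H=\sum_j\mathcal C_1\cdots\mathcal C_{j-1}(1-\mathcal C_j)h,$$
we have on $t\mathbb T^n$
$$|h-H|\le2n(1-t^2)^{-n/2}b\le2ne^mb.$$
The function $H$ is holomorphic in the open polydisc, so $\mu_t(H)=0$ by (S3). Therefore $|\mu_t(h)|\le2nt^{-m}e^mb$. Add the two bounds. ∎

Give $(\mathbb C^n)^q$ the norm $\|y\|=\max_l|y^l|_2$, where $y=(y^1,\dots,y^q)$.

**Proposition 5.** *Given $q\ge1$ and $R\ge1$, there are $\lambda$ and $\delta>0$ with the following property. For all large $m$, with $n=\lambda m$, there are a closed smooth $(0,q)$-form $F_m$ on $(\mathbb C^n)^q$ and a bounded linear functional $\mathcal T_m$ on the continuous $(0,q)$-forms on $\Delta^{nq}$ such that:*

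* **(a)** *$|\mathcal T_m(\bar\partial U)|\le\max_J\sup_{\Delta^{nq}}|U_J|$ whenever $U=\sum U_Jd\bar y_J$ and $\bar\partial U$ are continuous near $\Delta^{nq}$;*
* **(b)** *$\|D^kF_m(y)\|\le(k/\delta)^k$ for $\|y\|\le R$ and all $k\ge0$, with $0^0=1$;*
* **(c)** *$|\mathcal T_m(F_m)|\to\infty$.*

*Proof.* Put $\varepsilon=3(R+1)\eta_\lambda$. Since $\eta_\lambda=O(\sqrt{\log\lambda/\lambda})$, we can fix $\lambda$ so large that
$$\varepsilon<1,\qquad\gamma:=(e\sqrt\lambda)^{q-1}(2\varepsilon)^q<1.$$
Use the systems of Lemma 3. Constants below are independent of $m$.

*An analytic replacement for (3).* Let $\psi(s)=se^{1-s}$, and define
$$g(t)=t^m\int_0^{|t|^2/\varepsilon^2}\psi(s)^n\,ds,\qquad u=\sum_\alpha\sigma_\alpha\,g\circ\phi_\alpha.$$
On $[0,1]$ we have $\psi(s)\ge s$, so $g(1)\ge1/(n+1)$. On $[0,\frac19]$ we have $\psi<\frac13$, so $|g(t)|\le3^{-n}$ for $|t|\le\varepsilon/3$. By (S1) and $N\le2^n$,
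$$|\mu(u)|\ge\frac1{n+1}-\Big(\frac23\Big)^n\ge\frac1{2n}\tag{5}$$
for large $m$.

*Derivative bounds.* There is $\delta_0\in(0,1)$ such that $|w'-\bar w|\le\delta_0$ implies
$$\max(1,|w|^2)\,|\psi(ww')|^\lambda\le2,\qquad\text{and}\qquad|\psi(ww')|\le\tfrac12\ \text{ if }|w|\le\tfrac13.\tag{6}$$
Indeed, both inequalities are strict for $w'=\bar w$, since $\psi(s)\le1$ and $s\psi(s)\le4/e$ for $s\ge0$. The first expression tends to $0$ as $w\to\infty$, uniformly for $|w'-\bar w|\le1$, since $\operatorname{Re}(ww')\ge|w|^2-|w|$. Compactness gives $\delta_0$.

Write $w_\alpha=\phi_\alpha(z)/\varepsilon$ and $w'_\alpha=\phi_\alpha(z')/\varepsilon$. The $v_\alpha$ are real, so $\bar\partial u(z)=\omega(z,\bar z)$, where
$$\omega(z,z')=\varepsilon^{m-1}\sum_\alpha\sigma_\alpha w_\alpha^{m+1}\psi(w_\alpha w'_\alpha)^n\,d\bar\phi_\alpha$$
is entire in $(z,z')$.

Suppose $|z|_2\le R+1$ and $|z'-\bar z|_2\le\delta_0\varepsilon$. By (S2), all but $K$ indices have $|w_\alpha|\le\frac13$. By (6),
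$$\|\omega(z,z')\|\le\varepsilon^{m-1}(K2^m+N2^{-n})\le C(2\varepsilon)^m.\tag{7}$$

Let $F=\bar\partial u(y^1)\wedge\dots\wedge\bar\partial u(y^q)$ and $\delta=\delta_0\varepsilon/2$. For $\|y\|\le R$ and unit vectors $h_1,\dots,h_k$, the function $F(y+\sum t_ih_i)$ of real $t$ extends holomorphically, by substituting $(y+\sum t_ih_i,\ \bar y+\sum t_i\bar h_i)$ into the factors $\omega$. Estimate (7) applies to each factor when all $|t_i|\le\delta/k$. Cauchy's inequality gives
$$\|D^kF(y)\|\le C_1(2\varepsilon)^{qm}(k/\delta)^k,$$
with $C_1$ independent of $k$ and $m$. Thus $F_m=F/(C_1(2\varepsilon)^{qm})$ satisfies (b).

*The test functional.* For a $(0,q)$-form $G$, let $G_{j_1\dots j_q}$ be the coefficient of $d\bar y^1_{j_1}\wedge\dots\wedge d\bar y^q_{j_q}$. Put
$$\mathcal T(G)=\sum_{j_1,\dots,j_q}\int G_{j_1\dots j_q}\,d(\tau_{j_1}\otimes\dots\otimes\tau_{j_q}).$$
Then $\mathcal T(F)=\mu(u)^q$.

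For smooth $U$, the coefficient $(\bar\partial U)_{j_1\dots j_q}$ is a signed sum of $q$ terms. The $l$th term is $\partial/\partial\bar y^l_{j_l}$ of a coefficient of $U$ that does not depend on $j_l$. By Lemma 4, integrating in $y^l$ and summing over $j_l$ amounts to applying $\mu$ to that coefficient in the variable $y^l$. Hence
$$|\mathcal T(\bar\partial U)|\le q\Lambda^{q-1}\max_J\sup_{\Delta^{nq}}|U_J|.$$
Mollification extends this to continuous $U$ with continuous $\bar\partial U$. So $\mathcal T_m=\mathcal T/(q\Lambda^{q-1})$ satisfies (a). Finally, (5) gives
$$|\mathcal T_m(F_m)|\ge C^{-1}n^{1-2q}\gamma^{-m}\longrightarrow\infty.\qquad∎$$

### Proof of Theorem A

Let $\mathcal Z$ be the Fréchet space of closed $(0,q)$-forms satisfying (1), with the seminorms $p_S$ displayed there. Fix $S$ and a ball $B(a,2r)$.

With $C$ from (F), put $b=C\sqrt q/r$ and $R=1+b(S+\|a\|)$. Apply Proposition 5, and define
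$$\iota(y)=a+rI_{nq}y,\qquad\pi(x)=r^{-1}P_{nq}(x-a).$$
Then $\pi\circ\iota$ is the identity, and $\iota$ maps a neighborhood of $\Delta^{nq}$ into $B(a,2r)$. Also $\|D\pi\|\le b$, and $\|\pi(x)\|\le R$ for $\|x\|\le S$.

Set $T_m(f)=r^{1-q}\mathcal T_m(\iota^*f)$ and $f_m=\pi^*F_m$. The proof of (7), with the trivial bound $N$ in place of $K$, shows that each $f_m$ has uniform analytic bounds on all of $X$. So $f_m\in\mathcal Z$. Condition 1 of Lemma 2 follows from (a). By (b),
$$p_S(f_m)\le\sup_k\frac{b^{k+q}(k/\delta)^k}{M_k}.$$
The right side is independent of $m$. It is finite because $k^k\le e^kk!$ and $(M_k/k!)^{1/k}\to\infty$. By (c), $|T_m(f_m)|\to\infty$. Lemma 2 completes the proof. ∎

## 4. Solvability in L¹

Let $B_r$ be the ball of radius $r$ in $\ell_1^n$. For a form in finitely many variables, let $\|f\|_k$ be the supremum, over its domain, of the moduli of all Wirtinger derivatives of order at most $k$ of all its coefficients.

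The norm of a multilinear form on $\ell_1^n$ is controlled by its values on basis vectors. So on $\ell_1^n$ the norm $\|\cdot\|_k$ is equivalent to the Fréchet $C^k$ norm, with constants independent of $n$.

**Proposition 6.** *For $q\ge1$ there is a linear operator assigning to each closed smooth $(0,q)$-form $f$ on $B_4$ a smooth primitive $u$ on $B_{1/3}$, such that*
$$\|u\|_k\le C_{k,q}\|f\|_{k+1}\qquad\text{for all }k\ge0.$$
*The constants do not depend on $n$.*

The tori used in Step 3, and division by one coordinate at a time, come from Lempert's proof for $q=1$ [L2]. The new ingredient is the commutator identity (13) in doubled variables, which works in every degree.

*Proof.* Constants $C$ depend only on $k$ and $q$.

**Step 1: removing one variable.** Write $f=d\bar x_j\wedge a_j+a_j'$, where $a_j$ and $a_j'$ do not contain $d\bar x_j$. Fix a smooth $\vartheta$, compactly supported in $\{|\zeta|<2\}$ and equal to $1$ for $|\zeta|\le\frac32$. On
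$$V_j=\Big\{|x_j|<\tfrac32,\ \sum_{i\ne j}|x_i|<2\Big\}$$
define, with $dA$ denoting area measure,
$$s_j(x)=\frac1\pi\int_{\mathbb C}\frac{\vartheta(\zeta)\,a_j(x_1,\dots,x_{j-1},\zeta,x_{j+1},\dots,x_n)}{x_j-\zeta}\,dA(\zeta),\qquad h_j=f-\bar\partial s_j.$$
Then $\partial s_j/\partial\bar x_j=a_j$. Neither $s_j$ nor $h_j$ contains $d\bar x_j$. Since $h_j$ is closed, its coefficients are holomorphic in $x_j$. Moreover,
$$\|s_j\|_{k+1}+\|h_j\|_k\le C\|f\|_{k+1}.$$

**Step 2: a division formula.** On $W=\{(w,z):w\in B_{5/4},\ z\in B_{1/2}\}$ put
$$p_j(w,z)=(w_1,\dots,w_j,z_{j+1},\dots,z_n),\qquad0\le j\le n.$$
The maps $p_{j-1}$ and $p_j$ take values in $V_j$ and differ only in the $j$th coordinate. Define
$$g_j=\frac{p_j^*h_j-p_{j-1}^*h_j}{w_j-z_j},\qquad b=\sum_j\big(p_j^*s_j-p_{j-1}^*s_j\big).$$
The coefficients of $g_j$ are divided differences in a holomorphic variable. Thus $g_j$ is smooth and closed on $W$. Telescoping gives
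$$p_n^*f-p_0^*f=\sum_j(w_j-z_j)g_j+\bar\partial b.\tag{8}$$

We claim that
$$\|g_j\|_k+\|b\|_k\le C\|f\|_{k+1}.\tag{9}$$
For $g_j$, this follows from Cauchy's estimates in $x_j$. For $b$, fix a derivative of order at most $k$. It involves $w_j$ or $z_j$ for at most $k$ values of $j$, and each of these summands contributes at most $C\|f\|_{k+1}$. Every other summand contributes at most $C|w_j-z_j|\,\|f\|_{k+1}$, by the mean value theorem. Since $\sum|w_j-z_j|<2$, (9) follows.

Sort the terms of $g_j$ by the number of factors $d\bar w$:
$$g_j=g_j^0+\sum_id\bar w_i\wedge g_j^i+\cdots,$$
where $g_j^0$ and $g_j^i$ contain only differentials $d\bar z$. Define $b^0$ in the same way. Since $q\ge1$, every term of $p_n^*f$ contains some $d\bar w_i$. So (8) and $\bar\partial g_j=0$ give
$$-f(z)=\sum_j(w_j-z_j)g_j^0+\bar\partial_zb^0,\qquad\frac{\partial g_j^0}{\partial\bar w_i}=\bar\partial_zg_j^i.\tag{10}$$

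**Step 3: eliminating $w$.** Let $G(w,z)$ be a smooth form on $W$ containing only differentials $d\bar z$. Let $\kappa\in\mathbb N_0^n$. Let $\rho\in[0,1]^n$ satisfy $\sum\rho_i\le1$, with $\rho_i>0$ whenever $\kappa_i>0$. Put
$$A_\kappa(\rho)G(z)=\rho^{-\kappa}\int_{\mathbb T^n}G(\rho\theta,z)\,\theta^{-\kappa}d\theta,$$
where $\rho\theta=(\rho_i\theta_i)_i$. Set $r(0)=0$ and $r(\kappa)=\kappa/|\kappa|$ otherwise, and define
$$\Pi G(z)=\sum_\kappa z^\kappa A_\kappa(r(\kappa))G(z).$$

If $|\kappa|=d$ and $\rho$ lies on the segment from $r(\kappa)$ to $r(\kappa+e_j)$, then $\rho_i\ge\kappa_i/(d+1)$. Hence
$$\rho^{-\kappa}\le\frac{(d+1)^d}{\kappa^\kappa}\le e^{d+1}\frac{d!}{\kappa!}.\tag{11}$$
The multinomial theorem gives
$$\sum_\kappa e^{|\kappa|}\frac{|\kappa|!}{\kappa!}\,\xi^\kappa=\frac1{1-e\sum_i\xi_i}\qquad\Big(\xi_i\ge0,\ \sum\xi_i\le\tfrac13\Big).\tag{12}$$
On this set, the partial derivatives of any fixed order of (12), and of its product with $\sum\xi_j$, are bounded independently of $n$.

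Therefore $\Pi G$ converges locally uniformly with all derivatives on $B_{1/3}$, and $\|\Pi G\|_k\le C\|G\|_k$. We have $\Pi\bar\partial_z=\bar\partial\Pi$, because $z^\kappa$ is holomorphic. Also $\Pi G=G$ if $G$ is independent of $w$.

The expression $A_\kappa(r(\kappa))(w_jG)$ vanishes if $\kappa_j=0$, since then $w_j=0$ on the torus of integration. Otherwise it equals $A_{\kappa-e_j}(r(\kappa))G$. Shifting the index gives
$$\Pi\big((w_j-z_j)G\big)=z_j\sum_\kappa z^\kappa\big[A_\kappa(r(\kappa+e_j))-A_\kappa(r(\kappa))\big]G.\tag{13}$$

**Step 4: the primitive.** Let $\rho(t)=(1-t)r(\kappa)+t\,r(\kappa+e_j)$. Apply (2) in each variable that moves, and then the second identity in (10). This gives
$$\big[A_\kappa(r(\kappa+e_j))-A_\kappa(r(\kappa))\big]g_j^0=\bar\partial\beta_{\kappa j},$$
where
$$\beta_{\kappa j}(z)=2\int_0^1\rho(t)^{-\kappa}\sum_i\rho_i'(t)\int_{\mathbb T^n}g_j^i(\rho(t)\theta,z)\,\theta^{-\kappa-e_i}\,d\theta\,dt.$$
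Since $\sum_i|\rho_i'|\le2$, estimates (9) and (11) give
$$\|\beta_{\kappa j}\|_k\le Ce^{|\kappa|}\frac{|\kappa|!}{\kappa!}\|f\|_{k+1}.$$
Define
$$u=-\Pi b^0-\sum_j\sum_\kappa z_jz^\kappa\beta_{\kappa j}.$$
The Leibniz rule and (12), with $\xi_i=|z_i|$, give $\|u\|_k\le C\|f\|_{k+1}$ on $B_{1/3}$. Applying $\Pi$ to the first identity in (10) and using (13) gives $\bar\partial u=f$. ∎

### Proof of Theorem B

Translate and rescale so that $a=0$ and $R=4$. The subspaces $E\subset X$ that are $\beta$-isomorphic to some $\ell_1^n$ form a directed set with union $X$. Proposition 6 gives primitives $u_E$ of $f|_E$ on $E\cap B(0,1/(3\beta))$. Their derivatives of each order $j\le k+1$ are bounded independently of $E$.

Choose an ultrafilter containing all the sets $\{E:E\supset E_0\}$. Along it, take the limits of $u_E(x)$ and $D^ju_E(x)$, evaluated on fixed vectors. The limits are bounded multilinear forms $u(x)$ and $u^{(j)}(x)$.

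For $j<k$, Taylor's inequality passes to the limit:
$$\|u^{(j)}(x+h)-u^{(j)}(x)-u^{(j+1)}(x)h\|\le C_j\|h\|^2.$$
So does the Lipschitz bound for $u^{(j)}$ when $j\le k$. Thus $u$ is of class $C^k$ with $D^ju=u^{(j)}$, and $\bar\partial u=f$. We may take $c=1/(12\beta)$. ∎

## 5. The Cousin problem on ℓ^∞

Dineen [D] proved that every entire function on $\ell^\infty$ is bounded on the unit vectors $e_j$. We need a local version, and include his argument in the form required.

**Lemma 7.** *Every holomorphic function $H$ on $B(0,2)\subset\ell^\infty$ is bounded on $\{e_j\}$.*

*Proof.* We first show:

(∗) If $Q$ is a continuous polynomial with $Q(0)=0$ and $S\subset\mathbb N$ is infinite, there is an infinite $S'\subset S$ such that $|Q(y)|\le1$ whenever $\|y\|\le1$ and $\operatorname{supp}y\subset S'$.

If not, split $S$ into infinitely many infinite sets. This gives disjointly supported $y_l$ with $\|y_l\|\le1$ and $|Q(y_l)|>1$. The polynomial $Q(\sum_{l\le L}\theta_ly_l)$ is bounded on $\mathbb T^L$ independently of $L$. For each $l$, its coefficients of $\theta_l,\dots,\theta_l^{\deg Q}$ add up to $Q(y_l)$. By Parseval's identity its squared $L^2$ norm is at least $L/\deg Q$, a contradiction.

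Now write $H=\sum H_k$ in homogeneous polynomials, and put $Q_k=(3/2)^kH_k$. Cauchy's inequality on complex lines gives
$$\sup_k|Q_k(w)|<\infty\qquad\text{for each }w\text{ with }\|w\|\le1.\tag{14}$$
Suppose $H(e_j)$ is unbounded. Then there are an infinite set $S_0$ and degrees $k(j)\ge1$ with $|Q_{k(j)}(e_j)|\to\infty$ along $S_0$.

Start with $w^0=0$. At stage $s\ge1$, choose $j\in S_{s-1}$ with $|Q_{k(j)}(e_j)|\ge s$, and write $k_s=k(j)$. The coefficient of $\zeta^{k_s}$ in $Q_{k_s}(w^{s-1}+\zeta e_j)$ is $Q_{k_s}(e_j)$. So for some $\zeta\in\mathbb T$, the vector $w^s=w^{s-1}+\zeta e_j$ satisfies $|Q_{k_s}(w^s)|\ge s$. Apply (∗) to $Q_{k_s}(w^s+\cdot)-Q_{k_s}(w^s)$ to obtain an infinite set $S_s\subset S_{s-1}\setminus\{j\}$.

The coordinatewise limit $w$ has norm one, and $w-w^s$ is supported in $S_s$. Hence $|Q_{k_s}(w)|\ge s-1$ for all $s$, contradicting (14). ∎

### Proof of Theorem D

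After a translation and a dilation, $\Omega\supset B(0,2)$. It suffices to construct a class in $H^1(\ell^\infty,\mathcal O)$ whose restriction to $B(0,2)$ is nonzero.

**The cocycle.** By Lemma 3, choose $(m_j,\eta_j,K_j)$-systems $(v_{j\alpha},\phi_{j\alpha})$ in $\ell_\infty^{n_j}$ with
$$\eta_j\le\frac1{32j},\qquad jK_j4^{-m_j}\le2^{-j}.$$
Identify $\ell^\infty$ with the $\ell^\infty$-sum of these blocks. Let $u_j$ be $j$ times the function (3) of the $j$th block, and let $\mu_j$ be the corresponding measure. Then $\mu_j(u_j)=j$.

For $a\in\ell^\infty$, put $B_a=B(a,\frac1{16})$ and define the polynomial
$$h_{j,a}=j\sum_{\alpha:\ |\phi_{j\alpha}(a)|\ge3/16}\sigma_{j\alpha}\phi_{j\alpha}^{m_j}.$$
On $B_a$ the cutoffs for these indices equal $1$, and all other indices have $|\phi_{j\alpha}|\le\frac14$. If $j\ge\|a\|+1$, then at most $K_j$ cutoffs are nonzero at each point of $B_a$. For such $j$, therefore, $|u_j-h_{j,a}|\le2^{-j}$ on $B_a$. Hence
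$$U_a=\sum_j(u_j-h_{j,a})$$
converges uniformly on $B_a$. The differences $U_a-U_b$ are holomorphic and form a Čech cocycle.

**Nontriviality.** The first Čech cohomology of a cover injects into sheaf cohomology. So if the class vanished on $B(0,2)$, there would be a continuous function $U$ on $B(0,2)$ with every $U-U_a$ holomorphic.

On the $j$th block, $U-u_j$ is holomorphic, so $\mu_j(U)=j$. Hence $|U(x_j)|\ge j$ at some point $x_j=\theta_jv_{j\alpha_j}$ with $\theta_j\in\mathbb T$.

Define a linear isometry of $\ell^\infty$ by $\Phi(w)=(w_jx_j)_j$. For $\|w\|<2$, condition (S1) gives
$$u_j(\Phi w)=j\epsilon_jw_j^{m_j}\chi(w_j)$$
with constants $\epsilon_j\in\mathbb T$. The series
$$V(w)=\sum_jj\epsilon_jw_j^{m_j}\big(\chi(w_j)-1\big)$$
converges uniformly, since its $j$th term is at most $j8^{-m_j}$ in modulus. Also $V(e_j)=0$ for all $j$.

Locally, $U_a\circ\Phi-V$ is a uniformly convergent series of holomorphic polynomials. So $H=U\circ\Phi-V$ is holomorphic on $B(0,2)$. But $|H(e_j)|=|U(x_j)|\ge j$, contradicting Lemma 7. ∎

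Since $\ell^\infty$ is contractible, the exponential sequence shows that it also carries a topologically trivial holomorphic line bundle that is not holomorphically trivial.

## 6. Two consequences in Hilbert space

**Corollary 8.** *Let $B$ be the unit ball of $\ell^2$. The Hilbert manifold $B\times\mathbb C$ carries a formally integrable $C^\infty$ almost complex structure with no holomorphic chart at any point.*

*Proof.* Patyi [P, Theorem 3.1] proved that such a structure exists on $B\times\mathbb C$ whenever the unit ball $B$ of a Banach space carries a closed $C^\infty$ $(0,1)$-form that is exact on no open subset. Theorem A supplies the form. ∎

Mongodi [Mo] asked when the $\bar\partial$-equation for currents has a solution with bounded support. For a compactly supported measure on $\mathbb C^n$, it is necessary and sufficient that the measure annihilate entire functions. This criterion fails in Hilbert space.

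**Corollary 9.** *There is a compactly supported complex measure $\nu$ on $\ell^2$ that annihilates all entire functions, but is not $\bar\partial T$ for any metric current $T$ of bidimension $(0,1)$ with finite mass and bounded support.*

*Proof.* In mutually orthogonal finite-dimensional subspaces, choose systems with $\eta_j\le1/(16j^2)$ and $jK_j8^{-m_j}\le4^{-j}$. Let $\mu_j$ be their measures and $u_j$ the functions (3), extended by orthogonal projection. Put
$$\nu(h)=\sum_j2^{-j}\mu_j\big(h(\cdot/j)\big),\qquad\tilde u_j(x)=u_j(jx).$$
Then $\nu$ has compact support, annihilates entire functions, and satisfies $\nu(\tilde u_j)=2^{-j}$.

Suppose $\nu=\bar\partial T$. A current of bidimension $(0,1)$ vanishes on holomorphic differentials. By the chain rule, $\nu(\tilde u_j)$ is therefore the value of $T$ on the finite sum $\bar\partial\tilde u_j$, computed as in Lemma 1. Once $\operatorname{supp}T\subset B(0,j)$, the mass bound gives
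$$2^{-j}\le CjK_j8^{-m_j}\mathbf M(T)\le C4^{-j}\mathbf M(T).$$
This is impossible for large $j$. ∎
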